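\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}
\newtheorem{mainproposition}{Proposition}
\renewcommand{\themainproposition}{\Alph{mainproposition}}
\newtheorem{mainlemma}{Lemma}
\renewcommand{\themainlemma}{\Alph{mainlemma}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Lat}{\mathbb L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\lam}{\lambda^+_{\Sigma}}
\newcommand{\htop}{h_{\mathrm{top}}}
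\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Space-time entropy of smooth coupled map lattices]{Upper semicontinuity of space-time entropy for smooth coupled map lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space-time entropy of a $C^\infty$ coupled map lattice of finite range is upper semicontinuous. Neither hyperbolicity nor weak coupling is assumed. Consequently every continuous potential has an equilibrium state, and large periodic lattices have asymptotically no more entropy per site than the infinite lattice. In class $C^r$, $r>1$, we bound the loss of upper semicontinuity by the sum of the positive Lyapunov exponents per site, show that the bound is sharp, and prove that the space-time dynamics is a factor of a subshift.
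\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Coupled map lattices are basic models of spatially extended dynamics. Each site of $\Z^d$ carries a finite-dimensional state, which is updated by a smooth function of the neighboring states. The best known example is Kaneko's lattice \cite{Kan},
\begin{equation}\label{kaneko}
F(x)_u=(1-c)f(x_u)+\frac c2\bigl(f(x_{u-1})+f(x_{u+1})\bigr),\qquad f(x)=ax(1-x),
\end{equation}
on $[0,1]^{\Z}$, where $0\le a\le4$ and $0\le c\le 1$. The entropy of such a map is usually infinite. The meaningful invariant is the entropy per unit of time and per site, which is the entropy of the joint action of the dynamics and the translations. See Ruelle \cite{Rue82} and Collet and Eckmann \cite{CE} for this point of view on large systems.

The thermodynamic formalism for lattices was initiated by Bunimovich and Sinai \cite{BS}, and developed by Pesin and Sinai \cite{PS}, Bricmont and Kupiainen \cite{BK}, Jiang and Pesin \cite{JP}, and many others. These works treat weakly coupled expanding or hyperbolic maps, where Markov partitions turn the system into a spin model.

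In finite dimension, no hyperbolicity is needed for the existence of equilibrium states. Using Yomdin's theory \cite{Yom}, Newhouse \cite{New} proved that entropy is upper semicontinuous for every $C^\infty$ map of a compact manifold; see also Buzzi \cite{Buz}. This fails in class $C^r$ \cite{Mis73,DN}. The size of the failure, and the related problem of symbolic extensions, were studied in \cite{DM,Bur,BL,LY1}, and Luo and Yang \cite{LY2} recently obtained symbolic extensions in every finite dimension.

It is therefore natural to ask: \emph{does Newhouse's theorem hold for spatially extended systems? In particular, does every smooth coupled map lattice have a measure of maximal space-time entropy?} We know of no published answer outside hyperbolic regimes, even for the family \eqref{kaneko}. The finite-dimensional theorems cannot just be applied to large boxes. They control entropy below a scale which depends on the constant of the Yomdin--Gromov algebraic lemma, and hence on the size of the box. This remains so with the refined constants of \cite{BN}.

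Our bounds are modeled on those of Bai, Lin and Tian \cite{BLT}. They show that, for a $C^r$ diffeomorphism, the loss of upper semicontinuity at $\mu$ is at most $d^u\lambda_1^+(\mu)/r$, where $d^u$ is the unstable dimension of the approximating measures. Their idea is to sort orbits according to their derivatives before making Yomdin's polynomial approximation, and to subdivide only in the directions which can produce entropy. The resulting bound is proportional to a number of directions, so it still makes sense after division by the volume. We prove a bound of this kind with errors which are also proportional to the volume, and answer both questions affirmatively.

\subsection{Settings and results}
Fix integers $b,d,R\ge1$ and a nonempty compact set $K\subset\R^b$. Let $B_\ell=\{-\ell,\dots,\ell\}^d$. Write a real number $r>1$ as $r=p+\alpha$, with $p$ an integer and $0<\alpha\le1$. For a map between normed spaces, let $\|\cdot\|_r$ be the largest of the uniform norms of its derivatives of order at most $p$ and of the $\alpha$-H\"older constant of its $p$-th derivative.

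A \emph{$C^r$ local rule} is a map $\phi:(\R^b)^{B_R}\to\R^b$ with $\phi(K^{B_R})\subset K$ and $\|\phi\|_r<\infty$, where both spaces carry the supremum norm. It is $C^\infty$ if it is $C^r$ for all $r$. It defines the lattice map
\[
F(x)_u=\phi\bigl((x_{u+v})_{v\in B_R}\bigr),\qquad u\in\Z^d .
\]
After a cutoff away from $K$, this includes \eqref{kaneko}. It also includes every smooth finite-range rule on a closed manifold: embed the manifold as $K$ and compose the rule with the nearest point retraction.

Let $\Gamma=\Z\times\Z^d$. For $y\in K^\Gamma$, write $y_n=y(n,\cdot)$ for the row at time $n$. The group $\Gamma$ acts by translations on the compact space of orbits
\[
Y_\phi=\{y\in K^\Gamma:\ y_{n+1}=F(y_n)\text{ for all }n\in\Z\}.
\]
Let $\cM(\phi)$ be the set of $\Gamma$-invariant probability measures on $K^\Gamma$ carried by $Y_\phi$, with the weak* topology. By the natural extension, these correspond to the measures on $K^{\Z^d}$ which are invariant under $F$ and the translations. The \emph{space-time entropy} $h(\mu)$ is the entropy of the $\Gamma$-action. By the variational principle \cite{Mis76}, the topological entropy of this action is $\htop(\phi)=\sup_{\cM(\phi)}h$.

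The derivative $D_xF$ is a bounded operator on $\ell^2(\Z^d,\R^b)$. For an operator $X$ on such a space, put $|X|=(X^*X)^{1/2}$, and let $\tr_uX$ be the trace of its diagonal $b\times b$ block at the site $u$. The \emph{sum of the positive Lyapunov exponents per site} is
\begin{equation}\label{deflam}
\lam(\phi,\mu)=\lim_{q\to\infty}\frac{\Sigma_q}{q},\qquad
\Sigma_q=\int\tr_0\log^+|D_{y_0}F^q|\,d\mu(y).
\end{equation}
We show in Section~\ref{s:lyap} that this limit exists, is finite and is at least $h(\mu)$. For an uncoupled rule it is the usual sum of the positive exponents of the single-site map.

\begin{maintheorem}\label{A}
Let $1<r<\infty$, and let $\phi_n$, $\phi$ be $C^r$ local rules such that $\sup_n\|\phi_n\|_r<\infty$ and $\phi_n\to\phi$ in the $C^1$ norm. Suppose that $\mu_n\in\cM(\phi_n)$ converge to $\mu$. Then $\mu\in\cM(\phi)$, and
\begin{align}
\limsup_{n\to\infty}\Bigl(h(\mu_n)+\frac{\lam(\phi_n,\mu_n)}{r-1}\Bigr)&\le h(\mu)+\frac{\lam(\phi,\mu)}{r-1},\label{A1}\\
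\limsup_{n\to\infty}h(\mu_n)&\le h(\mu)+\frac{\lam(\phi,\mu)-h(\mu)}{r}.\label{A2}
\end{align}
\end{maintheorem}

Letting $r\to\infty$ gives the lattice version of Newhouse's theorem.

\begin{maincorollary}\label{CA}
For every $C^\infty$ local rule $\phi$, the function $h$ is finite and upper semicontinuous on $\cM(\phi)$. For every continuous $\psi:Y_\phi\to\R$, the function $h(\mu)+\int\psi\,d\mu$ attains its maximum. In particular there is a measure of maximal space-time entropy. Moreover, $\phi\mapsto\htop(\phi)$ is upper semicontinuous in the $C^\infty$ topology.
\end{maincorollary}

This applies to \eqref{kaneko} for all $a$ and $c$, and to coupled standard maps of any coupling strength.

Our estimates also hold with periodic boundary conditions, uniformly in the period. Let $F_L$ be the map of $K^{(\Z/L\Z)^d}$ defined by $\phi$.

\begin{maincorollary}\label{CB}
For every $C^\infty$ local rule $\phi$,
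\[
\limsup_{L\to\infty}L^{-d}\,\htop(F_L)\le\htop(\phi).
\]
If $K$ is a closed smooth manifold and $\rho_L$ is the spectral radius of $F_L$ on real homology, then $\limsup_L L^{-d}\log\rho_L\le\htop(\phi)$.
\end{maincorollary}

Markov partitions are not available in general, but a symbolic description survives.

\begin{maintheorem}\label{B}
Let $\phi$ be a $C^r$ local rule, $1<r\le\infty$. There are a $\Z^{d+1}$-subshift over a finite alphabet and a factor map $\pi$ from it onto $Y_\phi$ such that, for all $\mu\in\cM(\phi)$,
\[
\sup\{h(\xi):\ \xi\text{ invariant},\ \pi_*\xi=\mu\}=h(\mu)+\frac{\lam(\phi,\mu)}{r-1}.
\]
For $r=\infty$ the last term is read as zero.
\end{maintheorem}

Finally, neither constant in Theorem~\ref{A} can be lowered.

\begin{maintheorem}\label{C}
For every $d\ge1$ and $1<r<\infty$ there are $C^\infty$ local rules with $\|\phi_n-\phi\|_r\to0$, and measures $\mu_n\to\mu$ as in Theorem~\ref{A}, such that $h(\mu)=0<\lam(\phi,\mu)$ and equality holds in both \eqref{A1} and \eqref{A2}.
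\end{maintheorem}

Uncoupled rules give back finite-dimensional statements. For those we refer to the works cited above and make no claim of priority. We do not address the uniqueness of equilibrium states, or the reverse inequality in Corollary~\ref{CB}.

\subsection{The outline of the proof}
\subsubsection{Proof of Theorem~\ref{A}}\mbox{}

\noindent\textbf{One scale at a time.} We compare the entropies at resolutions $2^{-t}$ and $2^{-(1+\theta)t}$. For this purpose a space-time box of size polynomial in $t$ is large enough. We only record one row in every $q\approx\sqrt t$. A factor $N^{CN}$ in a count with $N$ variables then costs $O(\log t/\sqrt t)$ per site, which is summable over the scales.

\noindent\textbf{Counting in the degenerate directions.} We regard an orbit in the box as a solution of a system of $C^r$ equations. As in \cite{Yom}, we replace the equations by their Taylor polynomials. We sort the orbits by their derivatives and subdivide in only a few directions, a step which resembles \cite{BLT}. Here these are not unstable directions. They are the directions in which the linearized system has a singular value smaller than about $2^{-(r-1)t}$.

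\noindent\textbf{Summing over the scales.} A singular value $s$ is charged only at scales larger than about $s^{1/(r-1)}$, so its total cost is about $\log(1/s)/(r-1)$. The average of $\log s$ is $\lam\ge0$, by a formula of Thouless type. Hence the total cost is finite and of order $1/r$. Positivity of the exponents was used in this way by Craig and Simon \cite{CS} to control a density of states. For linear equations, the relation between entropy and such determinants goes back to \cite{LSW,Den}.

\subsubsection{Proof of Theorem~\ref{B}}
The same estimate verifies the criterion of Boyle and Downarowicz \cite{BD}, in the version for group actions due to Downarowicz and Zhang \cite{DZ}.

\subsubsection{Proof of Theorem~\ref{C}}
We take independent copies of the classical small horseshoes of \cite{Mis73,Buz}.

\section{Preliminaries}
In Sections 2 and 3 the lattice $\Lat$ is either $\Z^d$ or $(\Z/L\Z)^d$, and $\Gamma=\Z\times\Lat$. We write $B_\ell$ also for the image of $B_\ell$ in $\Lat$. All the definitions above make sense in both cases. Constants may depend on $b,d,R$, but never on $L$. Unless stated otherwise, vectors carry the Euclidean norm.

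\subsection{The \texorpdfstring{$C^r$}{Cr} size of the iterates}
Suppose that $\|\phi\|_r\le\Upsilon$. Then $\|F\|_r\le\Upsilon$ as a map of $\ell^\infty(\Lat,\R^b)$. By the chain rule and induction, there is $\Lambda=\Lambda(r,\Upsilon)\ge2$ such that
\begin{equation}\label{iter}
\|F^q\|_r\le\Lambda^q\qquad\text{for all }q\ge1.
\end{equation}
The coordinate $F^q(x)_u$ depends only on the restriction of $x$ to $u+B_{qR}$.

\subsection{Space-time entropy}
For a finite partition $\cP$ of $K$ and a finite set $W\subset\Gamma$, let $\cP^W$ be the partition of $K^\Gamma$ according to the $\cP$-names on $W$. We use Shearer's inequality \cite{CGFS}, also in its conditional form: if sets $W_i$ cover each point of $V$ at least $k$ times, then $H_\mu(\cP^V)\le\frac1k\sum_iH_\mu(\cP^{W_i})$. It gives
\begin{equation}\label{infrule}
h(\mu,\cP)=\inf_W\frac{H_\mu(\cP^W)}{\#W},
\end{equation}
and the infimum is the limit along any F\o lner sequence. We have $h(\mu)=\sup_\cP h(\mu,\cP)$, and the supremum is approached along any refining sequence of partitions whose diameters tend to zero.

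Fix $x_*\in\R^b$. For an integer $t\ge0$, let $\cP_t$ be the partition into the cubes $x_*+2^{-t}(k+[0,1)^b)$, $k\in\Z^b$. No constant will depend on $x_*$. Put $\Gamma_q=q\Z\times\Lat$ and
\[
h_{q,t}(\mu)=\frac1q\lim_{V}\frac{H_\mu(\cP_t^V)}{\#V},
\]
where $V$ runs along a F\o lner sequence in $\Gamma_q$.

\begin{lemma}\label{ent}
Let $\mu\in\cM(\phi)$.
\begin{enumerate}
\item If $q$ divides $q'$, then $h_{q',t}(\mu)\le h_{q,t}(\mu)\le h(\mu,\cP_t)$.
\item If $t'\ge t$ and $W\subset\Gamma_q$ is finite and nonempty, then
\[
h_{q,t'}(\mu)-h_{q,t}(\mu)\le\frac{1}{q\,\#W}H_\mu(\cP_{t'}^W\mid\cP_t^W).
\]
\item If $S\subset\Lat$ is finite and nonempty and $S^+=S+B_{qR}$, then
\[
q\,h_{q,t}(\mu)\le\frac1{\#S}H_\mu\bigl(\cP_t^{\{q\}\times S}\mid\cP_t^{\{0\}\times S^+}\bigr).
\]
\item If $\Lambda^{q_m}2^{-t_m}\to0$, then $h(\mu)\le\liminf_m h_{q_m,t_m}(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
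(1) Erasing rows does not increase entropy.

(2) Let $V\subset\Gamma_q$ run along a F\o lner sequence. There are $(1+o(1))\#V$ translates of $W$ by $\Gamma_q$ which meet $V$, and they cover each point of $V$ exactly $\#W$ times. Their union $V^+$ satisfies $\#(V^+\setminus V)=o(\#V)$. By Shearer's inequality conditioned on $\cP_t^{V^+}$,
\[
H_\mu(\cP_{t'}^V)\le H_\mu(\cP_t^{V^+})+(1+o(1))\frac{\#V}{\#W}H_\mu(\cP_{t'}^W\mid\cP_t^W).
\]
Divide by $q\#V$.

(3) Let $S_j$ be a F\o lner sequence in $\Lat$. In the same way,
\[
H_\mu\bigl(\cP_t^{\{q\}\times S_j}\mid\cP_t^{\{0\}\times S_j}\bigr)\le\frac{\#S_j}{\#S}H_\mu\bigl(\cP_t^{\{q\}\times S}\mid\cP_t^{\{0\}\times S^+}\bigr)+o(\#S_j).
\]
Add this over consecutive rows of $\Gamma_q$.

(4) Let $\cP$ be a finite partition whose boundary is null for the one-site marginal of $\mu$. For $0\le j<q_m$, the $\cP_{t_m}$-name of $y$ on $\{0\}\times B_{q_mR}$ determines $y(j,0)$ up to $\Lambda^{q_m}2^{-t_m}$ in the supremum norm. So it determines the $\cP$-cell of $y(j,0)$, unless this point is that close to $\partial\cP$. The probability of this exception does not depend on $j$ and tends to zero. By Fano's inequality, the corresponding conditional entropies are bounded by some $\beta_m\to0$. Summing over the sites of a large box gives $h(\mu,\cP)\le h_{q_m,t_m}(\mu)+\beta_m$. Now take the supremum over $\cP$.
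\end{proof}

\subsection{Lyapunov exponents and the linearized equation}\label{s:lyap}
For $y\in Y_\phi$, define an operator on $\ell^2(\Gamma,\R^b)$ by
\[
(\cT_yv)_n=v_n-D_{y_{n-1}}F\,v_{n-1}.
\]
It has finite range. Its norm is at most a constant $\Lambda_1\ge2$ which depends only on the $C^1$ norm of $\phi$. The \emph{density of singular values} of $\mu\in\cM(\phi)$ is the measure
\[
\cN_\mu(E)=\int\tr_0\mathbf 1_E(|\cT_y|)\,d\mu(y)
\]
on $[0,\Lambda_1]$. It has mass $b$ and is affine in $\mu$. By invariance, $\tr_0$ may be replaced by $\tr_g$ for any $g\in\Gamma$. For $0<\sigma\le1$ put
\[
\lambda^\sigma(\phi,\mu)=\int\log\max(s,\sigma)\,d\cN_\mu(s).
\]

We recall how traces per site are computed in finite volume. The symbol $\Tr$ is the trace of a matrix.

\begin{lemma}\label{szego}
Let $X_y$ be a measurable equivariant family of uniformly bounded operators of bounded range on $\ell^2(\Gamma,\R^b)$ or on $\ell^2(\Lat,\R^b)$. Let $W_j$ be a F\o lner sequence. Let $X_{y,j}$ be uniformly bounded matrices of bounded range on $(\R^b)^{W_j}$, measurable in $y$, whose entries agree with those of $X_y$ except within a fixed distance of the complement of $W_j$. Then, for every continuous function $f$,
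\[
\frac1{\#W_j}\int\Tr f(|X_{y,j}|)\,d\mu\longrightarrow\int\tr_0f(|X_y|)\,d\mu .
\]
\end{lemma}

\begin{proof}
If $f$ is an even polynomial, the diagonal blocks of $f(|X_{y,j}|)$ and $f(|X_y|)$ agree at all but $o(\#W_j)$ sites, and the claim follows from invariance. Even polynomials are dense in the continuous functions on a compact interval $[0,c]$.
\end{proof}

\begin{lemma}[Thouless formula]\label{thouless}
The limit \eqref{deflam} exists, and
\[
0\le\lam(\phi,\mu)=\int\log s\,d\cN_\mu(s)=\inf_{0<\sigma\le1}\lambda^\sigma(\phi,\mu).
\]
In particular, for $0<\sigma\le1$,
\begin{equation}\label{budget}
\int\log^+\frac\sigma s\,d\cN_\mu(s)=\lambda^\sigma(\phi,\mu)-\lam(\phi,\mu)\le b\log\Lambda_1 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Upper bound for $\Sigma_q$.} Let $T$ be the compression of $\cT_y$ to $W=\{0,\dots,q\}\times S$, where $S\subset\Lat$ is a box. This matrix is block triangular with identity blocks on the diagonal, so $\det T=1$. The block $X$ of $T^{-1}$ which maps row $0$ to row $q$ is the product of the compressions to $S$ of $D_{y_{q-1}}F,\dots,D_{y_0}F$.

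Let $k\le b\#S$ be the number of singular values of $X$ larger than one. Since $\det T=1$, the norm $\|{\wedge^k}T^{-1}\|$ is the product of all the singular values of $T$ except the $k$ smallest. Therefore
\[
\Tr\log^+|X|=\log\|{\wedge^k}X\|\le\log\|{\wedge^k}T^{-1}\|\le\Tr\log\max(|T|,\sigma)+b\,\#S\log\frac1\sigma .
\]
By Lemma~\ref{szego} we can choose $S=S_q\supset B_q$ so large that the integral of the left side is at least $(\Sigma_q-1)\#S$. The resulting sets $W$ form a F\o lner sequence in $\Gamma$. Integrate, divide by $\#W$ and apply Lemma~\ref{szego} to $\cT_y$. We get $\limsup_q\Sigma_q/q\le\lambda^\sigma(\phi,\mu)$. By monotone convergence,
\[
0\le\limsup_{q\to\infty}\frac{\Sigma_q}q\le\int\log s\,d\cN_\mu(s).
\]

\textbf{Lower bound for $\Sigma_q$.} The family $U=I-\cT$ belongs to the algebra of $b\times b$ matrices over $L^\infty(\mu)\rtimes\Gamma$. This von Neumann algebra has the finite trace $\tau=\int\tr_0\,d\mu$. We use the multiplicativity of the Fuglede--Kadison determinant: $\tau\log|XX'|=\tau\log|X|+\tau\log|X'|$ for all $X,X'$ in the algebra, the value $-\infty$ being allowed \cite{FK,HS}.

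Let $\omega$ be a complex number of modulus one. Multiplication of row $n$ by $\omega^n$ conjugates $I-U_y$ to $I-\omega U_y$ and preserves $\tr_0$. So $\tau\log|I-\omega U|$ does not depend on $\omega$. Taking the product over the $q$-th roots of unity gives
\[
q\int\log s\,d\cN_\mu(s)=\tau\log|I-U^q| .
\]
Now $|I-U^q|^2\le2(I+|U^q|^2)\le4\max(I,|U^q|)^2$, and $|U_y^q|$ acts on row $n$ as $|D_{y_n}F^q|$. By the operator monotonicity of the logarithm, the right side is at most $b\log2+\Sigma_q$. This proves the formula, and \eqref{budget} follows.
\end{proof}

The next lemma is Ruelle's argument \cite{Rue78}, with attention to the dimension.

\begin{lemma}[Ruelle inequality]\label{ruelle}
For every $\mu\in\cM(\phi)$ we have $h(\mu)\le\lam(\phi,\mu)$.
\end{lemma}

\begin{proof}
Fix $q$, and a box $S$ so large that $S^+=S+B_{qR}$ satisfies $\#S^+\le2\#S$. Put $N=b\#S$. Let $X_y$ be the derivative at $y$ of the map which sends $y_0|_{S^+}$ to $y_q|_S$. Let $s_1,\dots,s_N$ be its largest singular values.

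Let $t$ be large and magnify by $2^t$. The image of the cell of $\cP_t^{\{0\}\times S^+}$ containing $y$ lies in a translate of $X_y([-1,1]^{b\#S^+})+[-1,1]^N$. The unit cubes which meet this set lie in an ellipsoid with semi-axes $4\sqrt N\max(1,s_i)$. The ball of radius $\sqrt N$ in $\R^N$ has volume at most $(2\pi e)^{N/2}$. So there are at most $17^N\prod_i\max(1,s_i)$ such cubes. Parts (3) and (4) of Lemma~\ref{ent}, with $t\to\infty$, give
\[
q\,h(\mu)\le b\log17+\frac1{\#S}\int\Tr\log^+|X_y|\,d\mu .
\]
Complete $X_y$ by zero rows to a square matrix on $(\R^b)^{S^+}$, and let $S$ grow. By Lemma~\ref{szego}, $q\,h(\mu)\le b\log17+\Sigma_q$. Divide by $q$ and let $q\to\infty$.
\end{proof}

\subsection{The counting lemma}
The following lemma takes the place of the Yomdin--Gromov algebraic lemma. It produces no charts, but its constant is only $N^{O(N)}$. It belongs to the family of estimates for semi-algebraic sets in \cite{YC}. Its proof combines the tube method of Weyl with B\'ezout's theorem, as in \cite{Lotz}. We use B\'ezout's theorem in this form \cite{BCR}: $n$ real polynomials of degree at most $e$ in $n$ variables have at most $e^n$ nondegenerate common zeros.

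\begin{mainlemma}\label{count}
For each integer $p\ge1$ there is $C_p$ with the following property. Let $N\ge2$, $N'\le N$, $0\le k\le N$ and $m\ge1$ be integers, and let $P:\R^N\to\R^{N'}$ be a polynomial map of degree at most $p$. Let $Z$ be the set of $z\in[0,m)^N$ such that $|P(z)|\le1$ and the $N\times N$ matrix $|D_zP|$ has at most $k$ eigenvalues smaller than $1$. Then $Z$ meets at most $N^{C_pN}m^k$ of the cubes $j+[0,1)^N$, $j\in\Z^N$.
\end{mainlemma}

\begin{proof}
\textbf{First step: subdivision in $k$ directions.} Let $z\in Z$. Let $V$ be spanned by orthonormal eigenvectors of $|D_zP|$ for its $k$ smallest eigenvalues. Choose a set $J$ of $k$ coordinates for which the projection $v\mapsto v_J$ has the largest determinant on $V$, in absolute value. By Cramer's rule, each coordinate on $V$ is a combination of those in $J$ with coefficients in $[-1,1]$. Hence $|v|\le N|v_J|$ for $v\in V$.

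Write an arbitrary vector as $v=v'+v''$, with $v'\in V$ and $v''\perp V$. The images of $v'$ and $v''$ under $D_zP$ are orthogonal, so $|v''|\le|D_zPv''|\le|D_zPv|$. Also $|v'|\le N(|v_J|+|v''|)$. Thus
\begin{equation}\label{imm}
|v|\le3N\,\bigl|(D_zPv,\,v_J)\bigr|\qquad\text{for all }v\in\R^N .
\end{equation}
Split $Z$ according to $J$ and to the integer part $j_0\in\Z^J$ of $z_J$. There are at most $2^Nm^k$ pieces. It suffices to show that each piece $Z'$ meets at most $N^{O_p(N)}$ cubes.

Choose a finite set $A\subset Z'$ with one point in each of these cubes. The cubes lie in the closed $\sqrt N$-neighborhood of $A$. So it suffices to bound the volume of this neighborhood by $N^{O_p(N)}$.

\textbf{Second step: a smooth domain containing $A$.} Put
\[
\Psi(z)=(P(z),\,z_J-j_0),\qquad \mathsf G(z)=(D_z\Psi)^*D_z\Psi .
\]
The map $\Psi$ has at most $2N$ components. On $Z'$ we have $|\Psi|^2\le N+1$, and $\Tr\mathsf G^{-1}\le9N^3$ by \eqref{imm}. Consider the polynomials
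\[
\Theta_1=4N-|\Psi|^2,\qquad\Theta_2=10N^3\det\mathsf G-\Tr\adj\mathsf G,\qquad\Theta_3=2m^2N-|z|^2 .
\]
The set $O$ where all three are positive is open and bounded, and it contains $Z'$. Since $\adj\mathsf G$ is positive semidefinite, on $O$ we have $\det\mathsf G>0$ and $\Tr\mathsf G^{-1}<10N^3$. So, on $O$,
\begin{equation}\label{onO}
|\Psi|<2\sqrt N,\qquad|v|\le4N^2|D\Psi\,v|\quad\text{for all }v .
\end{equation}
The product $\Theta=\Theta_1\Theta_2\Theta_3$ has degree at most $4pN$. It is positive on $O$ and vanishes on $\partial O$. Choose a regular value $c$ of $\Theta$ with $0<c<\min_A\Theta$. Then $O_c=\{z\in O:\Theta(z)\ge c\}$ is compact, contains $A$, and has the smooth boundary $\partial O_c=\{z\in O:\Theta(z)=c\}$.

\textbf{Third step: the volume of the domain.} For a set $I$ of $N$ components of $\Psi$, let $\Psi_I$ be the corresponding map to $\R^N$. By \eqref{onO} and the Cauchy--Binet formula, $1\le(4N^2)^N\sum_I|\det D\Psi_I|$ on $O$. There are at most $4^N$ sets $I$. Each $\Psi_I$ maps $O$ into a cube of side $4\sqrt N$, and each value has at most $p^N$ nondegenerate preimages. By the area formula,
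\[
\vol O_c\le(4N^2)^N\,4^N\,p^N\,(4\sqrt N)^N .
\]

\textbf{Fourth step: the volume of the tube.} Consider the $N$-dimensional manifold
\[
\mathcal S=\{(z,s)\in\partial O_c\times\R:\ |s\nabla\Theta(z)|<2\sqrt N\},
\]
and the maps on it given by
\[
\Phi(z,s)=z+s\nabla\Theta(z),\qquad\Xi(z,s)=\bigl(\Psi(z),\,s\nabla\Theta(z)\bigr).
\]
A point outside $O_c$ at distance at most $\sqrt N$ from $A$ belongs to $\Phi(\mathcal S)$: take for $z$ a nearest point of $O_c$.

By \eqref{onO}, $|D\Phi\,\xi|\le5N^2|D\Xi\,\xi|$ for every tangent vector $\xi$ of $\mathcal S$. Hence
\[
|\Jac\Phi|\le(5N^2)^N\sum_I|\Jac\Xi_I|,
\]
where $I$ runs over at most $8^N$ sets of $N$ components of $\Xi$. Each $\Xi_I$ takes values in a cube of side $4\sqrt N$. A preimage of $w$ at which $\Jac\Xi_I\ne0$ is a nondegenerate solution of the system $\Theta(z)=c$, $\Xi_I(z,s)=w$. These are $N+1$ equations of degree at most $4pN$ in $N+1$ variables. By the area formula again,
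\[
\vol\Phi(\mathcal S)\le(5N^2)^N\,8^N\,(4pN)^{N+1}(4\sqrt N)^N .
\]
Both volumes are $N^{O_p(N)}$, as required.
\end{proof}

\section{Bounding the entropy at small scales}
Let $q(t)$ be the largest power of $2$ which does not exceed $\sqrt t$. All our upper bounds follow from one estimate, which is uniform in the rule, the measure and the lattice.

\begin{mainproposition}\label{main}
Let $1<r<\infty$, $\Upsilon>0$, $\gamma>0$ and $0<\sigma\le1$. There is $t_*$ such that, for every lattice $\Lat$ as above, every local rule with $\|\phi\|_r\le\Upsilon$, every $\mu\in\cM(\phi)$ and every integer $t\ge t_*$,
\[
h(\mu)\le h_{q(t),t}(\mu)+\frac{\lambda^\sigma(\phi,\mu)-\lam(\phi,\mu)}{r-1}+\gamma .
\]
\end{mainproposition}

\subsection{The choices of the scales and boxes}
Choose $0<\theta<\frac14\min(1,r-1)$ so small that $a=(r-1-3\theta)/(1+2\theta)$ satisfies
\begin{equation}\label{theta}
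\Bigl(\frac1{(1-\theta^2)a}-\frac1{r-1}\Bigr)b\log\Lambda_1\le\frac\gamma2 .
\end{equation}
For an integer $t\ge2$, put
\begin{gather*}
t'=\lceil(1+\theta)t\rceil,\qquad q=q(t),\qquad\eta=2^{-(r-1-2\theta)t},\\
S=B_{t^2},\qquad W=\{0,q,\dots,(t-1)q\}\times S,\qquad N=b\,\#W .
\end{gather*}
Then $2\le N\le bt(2t^2+1)^d$ and $\sqrt t/2\le q\le\sqrt t$. Also $\eta2^{-t'}\ge\frac12\,2^{-(r-\theta)t}$. So we can take $t_*$ so large that, for $t\ge t_*$,
\begin{equation}\label{large}
t'\le(1+2\theta)t,\qquad\theta^{-1}\le2^{\theta t},\qquad2^{-at}\le\sigma,\qquad\sqrt N\Lambda^q2^{-rt}\le\tfrac12\eta2^{-t'} .
\end{equation}
Below, $C$ denotes constants which depend only on $b,d,R,r$.

Let $S^\circ=\{u:u+B_{qR}\subset S\}$. For $z\in(\R^b)^W=\R^N$ define
\[
G(z)_{j,u}=z(jq,u)-F^q(z_{(j-1)q})_u,\qquad1\le j<t,\quad u\in S^\circ .
\]
This is a map from $\R^N$ to $\R^{N'}$ with $N'\le N$, and $G(y|_W)=0$ for every $y\in Y_\phi$. Let $\kappa(y)$ be the number of eigenvalues of $|D_{y|_W}G|$ which are smaller than $\eta$.

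\subsection{Entropy and the counting lemma}
\begin{lemma}\label{one}
For $t\ge t_*$,
\[
H_\mu(\cP_{t'}^W\mid\cP_t^W)\le CN\log N+(t'-t)\log2\int\kappa\,d\mu .
\]
\end{lemma}

\begin{proof}
A cell of $\cP_t^W$ corresponds to a cube $Q=z_0+[0,2^{-t})^N$. Let $P$ be the Taylor polynomial of degree $p$ of $G$ at $z_0$. By \eqref{iter}, Taylor's formula in the supremum norms, and \eqref{large}, we have on $Q$
\[
|G-P|\le\sqrt N\Lambda^q2^{-rt}\le\tfrac12\eta2^{-t'},\qquad
\|DG-DP\|\le\sqrt N\Lambda^q2^{-(r-1)t}\le\tfrac12\eta .
\]
Suppose that $y\in Y_\phi$, $y|_W\in Q$ and $\kappa(y)=k$. Then $|P|\le\frac12\eta2^{-t'}$ at the point $y|_W$. By the min-max principle, $|DP|$ has at most $k$ eigenvalues smaller than $\eta/2$ at this point. Apply Lemma~\ref{count} with $m=2^{t'-t}$ to the polynomial map
\[
z\longmapsto 2\eta^{-1}2^{t'}P(z_0+2^{-t'}z).
\]
It shows that all these $y$ lie in at most $N^{C_pN}2^{(t'-t)k}$ cells of $\cP_{t'}^W$. Conditioning on $\kappa$, which takes at most $N+1$ values, we get
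\[
H_\mu(\cP_{t'}^W\mid\cP_t^W)\le\log(N+1)+C_pN\log N+(t'-t)\log2\int\kappa\,d\mu .\qedhere
\]
\end{proof}

\subsection{The number of degenerate directions}
The map $G$ changes with the scale. The next lemma bounds $\kappa$ at every scale in terms of the single measure $\cN_\mu$.

\begin{lemma}\label{two}
For $t\ge t_*$,
\[
\frac1{q\,\#W}\int\kappa\,d\mu\le\frac{\cN_\mu([0,\eta/\theta])}{1-\theta^2}+\frac C{t^{3/2}} .
\]
\end{lemma}

\begin{proof}
Fix $y\in Y_\phi$ and write $DG=D_{y|_W}G$. There is a subspace $V\subset\R^N$ of dimension $\kappa(y)$ on which $|DGv|\le\eta|v|$. Let $S^{\circ\circ}=\{u:u+B_{2qR}\subset S\}$. Let $V_0$ consist of the vectors of $V$ which vanish on the rows $0$ and $(t-1)q$, and at all sites outside $S^{\circ\circ}$.

Either $S=\Lat$, or $S$ is a cube of side $2t^2+1$. In both cases $\#(S\setminus S^{\circ\circ})\le Cqt^{-2}\#S$. Since $\#W=t\#S$, it follows that
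\begin{equation}\label{codim}
\kappa(y)-\dim V_0\le b\bigl(2\#S+t\,\#(S\setminus S^{\circ\circ})\bigr)\le Ct^{-3/2}q\,\#W .
\end{equation}

Extend $v\in V_0$ by zero to $\Gamma_q$. Then fill in the other rows by the linearized dynamics:
\[
\tilde v_{jq+i}=D_{y_{jq}}F^i\,v_{jq},\qquad j\in\Z,\quad0\le i<q .
\]
The map $v\mapsto\tilde v$ is linear, and $|\tilde v|\ge|v|$. The support of $\tilde v$ lies in the set $\widetilde W=\{0,\dots,tq-1\}\times S$, which has $q\#W$ points.

The vector $\cT_y\tilde v$ vanishes on the rows outside $q\Z$. Its row $jq$ is
\[
v_{jq}-D_{y_{(j-1)q}}F^q\,v_{(j-1)q}.
\]
This row is supported in $S^{\circ\circ}+B_{qR}\subset S^\circ$, and it is zero unless $1\le j<t$. Therefore
\[
|\cT_y\tilde v|=|DGv|\le\eta|\tilde v| .
\]
Let $\Pi_y=\mathbf 1_{[0,\eta/\theta]}(|\cT_y|)$. The last inequality implies $\langle\Pi_y\tilde v,\tilde v\rangle\ge(1-\theta^2)|\tilde v|^2$. Sum over an orthonormal basis of $\{\tilde v:v\in V_0\}$. Since $\Pi_y\ge0$, we obtain
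\[
(1-\theta^2)\dim V_0\le\sum_{g\in\widetilde W}\tr_g\Pi_y .
\]
The integral of the right side is $q\,\#W\,\cN_\mu([0,\eta/\theta])$. Together with \eqref{codim}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}
Let $t\ge t_*$. Since $q(t)$ divides $q(t')$, parts (1) and (2) of Lemma~\ref{ent} and Lemmas~\ref{one} and~\ref{two} give
\[
h_{q(t'),t'}(\mu)-h_{q(t),t}(\mu)\le\frac{C\log t}{\sqrt t}+\frac{(t'-t)\log2}{1-\theta^2}\,\cN_\mu([0,\eta/\theta]).
\]
For $t\le w\le t'$ we have $\eta/\theta\le2^{-(r-1-3\theta)t}\le2^{-aw}$, by \eqref{large}. So the last term is at most
\[
\frac{\log2}{1-\theta^2}\int_t^{t'}\cN_\mu([0,2^{-aw}])\,dw .
\]

Put $t_0=t$ and $t_{m+1}=(t_m)'$. Then $t_m\ge(1+\theta)^mt$. After increasing $t_*$, we therefore have $\sum_mC\log t_m/\sqrt{t_m}\le\gamma/2$. Add the inequalities over $m$. Lemma~\ref{ent}(4) applies, because $\Lambda^{q(t_m)}2^{-t_m}\to0$. With Fubini's theorem we obtain
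\begin{align*}
h(\mu)-h_{q(t),t}(\mu)&\le\frac\gamma2+\frac{\log2}{1-\theta^2}\int_t^\infty\cN_\mu([0,2^{-aw}])\,dw\\
&=\frac\gamma2+\frac1{(1-\theta^2)a}\int\log^+\frac{2^{-at}}s\,d\cN_\mu(s).
\end{align*}
Since $2^{-at}\le\sigma$, the proposition follows from \eqref{budget} and \eqref{theta}.\qed

\section{Proof of Theorems A, B and C}

\subsection{Proof of Theorem~\ref{A}}
The measure $\mu$ is invariant, and
\[
\int|y(1,0)-F(y_0)_0|\,d\mu=\lim_{n\to\infty}\int|y(1,0)-F(y_0)_0|\,d\mu_n=0,
\]
because $\phi_n\to\phi$ uniformly. So $\mu\in\cM(\phi)$.

The moment of order $2j$ of $\cN_\mu$ is $\int\tr_0(\cT_y^*\cT_y)^j\,d\mu$. The integrand is a polynomial in the first derivatives of $\phi$, evaluated at finitely many translates of $y$. Hence all even moments of the densities of singular values of $(\phi_n,\mu_n)$ converge to those of $(\phi,\mu)$. These measures live on a fixed compact interval, so
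\begin{equation}\label{conv1}
\lambda^\sigma(\phi_n,\mu_n)\longrightarrow\lambda^\sigma(\phi,\mu)\qquad\text{for every }0<\sigma\le1 .
\end{equation}

Choose $x_*$ so that the boundaries of all the $\cP_t$ are null for the one-site marginal of $\mu$. Then $H_{\mu_n}(\cP_t^W)\to H_\mu(\cP_t^W)$ for every finite $W$. By \eqref{infrule} and Lemma~\ref{ent}(1),
\begin{equation}\label{conv2}
\limsup_{n\to\infty}h_{q(t),t}(\mu_n)\le h(\mu,\cP_t)\le h(\mu).
\end{equation}

Given $\gamma$ and $\sigma$, Proposition~\ref{main} provides one value of $t$ which works for all $n$. By \eqref{conv1} and \eqref{conv2},
\[
\limsup_{n\to\infty}\Bigl(h(\mu_n)+\frac{\lam(\phi_n,\mu_n)}{r-1}\Bigr)\le h(\mu)+\frac{\lambda^\sigma(\phi,\mu)}{r-1}+\gamma .
\]
Letting $\gamma,\sigma\to0$ proves \eqref{A1}, by Lemma~\ref{thouless}. By Lemma~\ref{ruelle}, the left side of \eqref{A1} is at least $\frac r{r-1}\limsup_nh(\mu_n)$. This gives \eqref{A2}.\qed

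\subsection{Proof of the corollaries}\mbox{}

\noindent\textbf{Proof of Corollary~\ref{CA}.} Entropy is bounded by $b\log\Lambda_1$, by Lemmas~\ref{thouless} and~\ref{ruelle}. Suppose that $\phi_n\to\phi$ in the $C^\infty$ topology and that $\mu_n\in\cM(\phi_n)$ converge to $\mu$. Then \eqref{A2} holds for every $r$, so $\limsup_nh(\mu_n)\le h(\mu)$.

Taking $\phi_n=\phi$ shows that $h$ is upper semicontinuous on the nonempty compact set $\cM(\phi)$. So $h(\mu)+\int\psi\,d\mu$ attains its maximum. For the last assertion, let $\mu_n$ be a measure of maximal entropy for $\phi_n$, and pass to convergent subsequences.\qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{CB}.} Choose an $F_L$-invariant measure with entropy at least $\htop(F_L)-1$. Averaging it over the translations of $(\Z/L\Z)^d$ does not change its entropy. The natural extension of the average is a measure $\mu_L$ as in Section 2, for the lattice $(\Z/L\Z)^d$, and
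\[
h(\mu_L)\ge L^{-d}(\htop(F_L)-1).
\]

Regard configurations on the torus as periodic configurations on $\Z^d$. Pass to a subsequence which realizes the upper limit, and along which the lifted measures converge to some $\mu\in\cM(\phi)$. A fixed finite subset of $\Z^{d+1}$ embeds in $\Z\times(\Z/L\Z)^d$ when $L$ is large. Likewise, a fixed even moment of $\cN_{\mu_L}$ is given by the same local formula as on $\Z^d$ when $L$ is large. Thus \eqref{conv1} and \eqref{conv2} hold along this subsequence.

Proposition~\ref{main} is uniform in $L$, and Lemma~\ref{ruelle} holds for each $L$. So the proof of Theorem~\ref{A} gives \eqref{A2} for this sequence and for every $r$. Therefore $\limsup_Lh(\mu_L)\le h(\mu)\le\htop(\phi)$. The second assertion follows from Yomdin's inequality $\log\rho_L\le\htop(F_L)$ \cite{Yom}.\qed

\subsection{Proof of Theorem~\ref{B}}
We use two results on actions of $\Gamma=\Z^{d+1}$ on compact metric spaces. First, every action has a zero-dimensional extension which is \emph{principal}, meaning that each invariant measure has the same entropy as its image. This is proved in \cite{Huc} for free actions. The general case follows by first taking the product with a free odometer. Second, we have the following criterion.

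\begin{theorem}[\cite{DZ}; see \cite{BD} for $\Z$-actions]\label{DZ}
Let $\Gamma$ act on a zero-dimensional compact metric space $Y'$. Let $\cR_l$ be a refining sequence of finite clopen partitions whose diameters tend to zero, and put $h_l(\mu')=h(\mu',\cR_l)$. Let $E$ be a finite affine function on the invariant measures such that every $E-h_l$ is nonnegative and upper semicontinuous. Then $Y'$ is a factor of a subshift over a finite alphabet, in such a way that the supremum of the entropies of the lifts of each $\mu'$ is $E(\mu')$.
\end{theorem}

Let $Y'$ be a principal zero-dimensional extension of $Y_\phi$. For an invariant measure $\mu'$ on $Y'$, write $\mu$ for its image. Suppose first that $r<\infty$, and put
\[
E(\mu')=h(\mu)+\frac{\lam(\phi,\mu)}{r-1}.
\]
This function is finite and affine, and $E\ge h_l$.

Fix $\gamma$ and $\sigma$. Take $t\ge t_*$ with $b\log2/q(t)\le\gamma$. For large $l$, the values of $y(0,0)$ on a cell of $\cR_l$ meet at most $2^b$ cubes of $\cP_t$. Hence
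\[
h_{q(t),t}(\mu)\le h_l(\mu')+\frac{b\log2}{q(t)} .
\]
By Proposition~\ref{main}, for all large $l$ and all $\mu'$,
\begin{equation}\label{super}
(E-h_l)(\mu')\le\frac{\lambda^\sigma(\phi,\mu)}{r-1}+2\gamma .
\end{equation}
The right side is continuous in $\mu'$, by \eqref{conv1}.

For $l\ge k$, the argument of Lemma~\ref{ent}(2) gives
\[
(h_l-h_k)(\mu')=\inf_W\frac{H_{\mu'}(\cR_l^W\mid\cR_k^W)}{\#W},
\]
where $\cR_l^W$ is the join of the translates of $\cR_l$ indexed by $W$. So $h_l-h_k$ is upper semicontinuous. Let $\mu_n'\to\mu'$, and write $E-h_k=(E-h_l)+(h_l-h_k)$. Then \eqref{super} and the inequality $h_l(\mu')\le h(\mu)$ yield
\[
\limsup_{n\to\infty}(E-h_k)(\mu'_n)\le\frac{\lambda^\sigma(\phi,\mu)}{r-1}+2\gamma+h(\mu)-h_k(\mu').
\]
Letting $\gamma,\sigma\to0$ shows that $E-h_k$ is upper semicontinuous.

If $r=\infty$, put $E(\mu')=h(\mu)$. Apply \eqref{super} with $\sigma=1$ and an arbitrarily large finite smoothness. By \eqref{budget}, $h_l\to E$ uniformly. So $E-h_k$ is a uniform limit of the upper semicontinuous functions $h_l-h_k$, and is itself upper semicontinuous.

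In both cases Theorem~\ref{DZ} applies. Composing its factor map with $Y'\to Y_\phi$ proves Theorem~\ref{B}.\qed

\subsection{Proof of Theorem~\ref{C}}
Take $b=1$ and $K=[0,4]$. Choose a smooth compactly supported function $f$ with $f(K)\subset K$, such that $f(x)=4x$ on $[0,\frac34]$ and $f=0$ on $[0.9,2.1]$. Choose a smooth function $0\le\chi\le1$ which is supported in $[0.9,2.1]$ and equal to $1$ on $[1,2]$. For large $n$ put
\[
m_n=\lfloor4^{n/r}/n\rfloor,\qquad f_n(x)=f(x)+3\cdot4^{-n}\chi(x)\sin^2(\pi m_nx).
\]
Then $f_n(K)\subset K$, and $\|f_n-f\|_r=O(4^{-n}m_n^r)\to0$.

For $x\in[1,2]$ we have
\[
0\le f_n^j(x)\le3\cdot4^{j-1-n}\quad(1\le j\le n),\qquad f_n^{n+1}(x)=3\sin^2(\pi m_nx).
\]
So $f_n^{n+1}$ maps $2m_n$ disjoint subintervals of $[1,2]$ onto $[1,2]$. On these subintervals the modulus of its derivative lies between $m_n$ and $10m_n$. Take the uniform Bernoulli measure on this horseshoe, and average its first $n+1$ images. We obtain an $f_n$-invariant measure $\nu_n$. Its entropy and its Lyapunov exponent both equal $(\log m_n+O(1))/(n+1)$, which tends to $(\log4)/r$. Moreover $\nu_n\to\delta_0$.

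Let $\phi_n(x)=f_n(x_0)$ and $\phi(x)=f(x_0)$. Let $\mu_n$ be the law of independent copies of the natural extension of $\nu_n$, one at each site. Then $\mu_n$ converges to the Dirac measure $\mu$ at the zero configuration, and
\[
h(\mu)=0,\qquad\lam(\phi,\mu)=\log4,\qquad\lim_nh(\mu_n)=\lim_n\lam(\phi_n,\mu_n)=\frac{\log4}r .
\]
Both sides of \eqref{A1} equal $(\log4)/(r-1)$, and both sides of \eqref{A2} equal $(\log4)/r$.\qed

\end{document}
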